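\documentclass[a4paper,12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\alg}[1]{\textnormal{\texttt{#1}}}
\newcommand{\OPT}{\alg{OPT}}
\newcommand{\MTF}{\alg{MTF}}
\newcommand{\TS}{\alg{TS}}
\newcommand{\BIT}{\alg{BIT}}
\newcommand{\COMB}{\alg{COMB}}
\newcommand{\IND}{\alg{IND}}
\newcommand{\COR}{\alg{COR}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\prob}{prob}

\title{List Update Below the Projective Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since 1995, the best known competitive ratio for the list update problem has
been $1.6$, the ratio of the randomized algorithm \COMB. Amb\"uhl, G\"artner
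and von Stengel proved that no projective algorithm does better in the partial
cost model. We show that $1.6$ is not optimal: for an absolute constant
$\delta>0$ there is a $(1.6-\delta)$-competitive randomized algorithm for lists
of every length, in both the partial and the full cost model. We also extend
the lower bound of $1.6$ for projective algorithms to the full cost model.
Hence, in both models, the best projective algorithm is strictly worse than the
best algorithm.

\medskip\noindent
\textbf{Keywords:} list update, competitive analysis, randomized algorithms,
regularity lemma.

\medskip\noindent
\textbf{AMS subject classifications:} 68W27, 68W20, 68P05.
\end{abstract}

\section{Introduction}

In the \emph{list update problem}, $n$ items are kept in a linear list, and a
sequence $\sigma$ of requests to them is served online. An access to position
$i$ costs $i$ in the \emph{full cost model} and $i-1$ in the \emph{partial cost
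model}. The accessed item may then be moved forward by a \emph{free exchange}.
Every other swap of two neighbors is a \emph{paid exchange} and costs one. Let
$\OPT(\sigma)$ be the optimal offline cost. A randomized algorithm is
\emph{$c$-competitive} (against an oblivious adversary) if its expected cost is
at most $c\cdot\OPT(\sigma)+b$, where $b$ may depend on $n$ but not on~$\sigma$.

The move-to-front rule \MTF\ \cite{ST} and the timestamp algorithm \TS\
\cite{Al} are $2$-competitive. Irani \cite{Ir} showed that randomization helps,
and Reingold, Westbrook and Sleator \cite{RWS} gave the $1.75$-competitive
algorithm \BIT. The algorithm \COMB\ of Albers, von Stengel and Werchner
\cite{ASW} runs \BIT\ with probability $4/5$ and \TS\ otherwise, and is
$1.6$-competitive. To our knowledge this is still the best upper bound; see the
recent accounts in \cite{ALS,Ba}. The best lower bounds are $1.5$ in the full
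cost model \cite{Te} and $1.50115$ in the partial cost model \cite{AGS01,Am}.

A deterministic algorithm is \emph{projective} if the order of any two items
depends only on the initial list and the requests to these two items. A
randomized algorithm is projective if it is a distribution over such
algorithms. Amb\"uhl, G\"artner and von Stengel \cite{AGS} characterized the
projective algorithms and proved that, on three or more items, none is better
than $1.6$-competitive in the partial cost model. They asked whether this bound
extends to the full cost model, and whether there are better algorithms that
are not projective.

\paragraph{Our results.} We answer both questions affirmatively.

\begin{theorem}\label{t-upper}
There are an absolute constant $\delta>0$ and a randomized online algorithm,
using only free exchanges, whose expected cost is at most
\[
(1.6-\delta)\,\OPT(\sigma)+O(n^2)
\]
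for every initial list of $n$ items and every $\sigma$, in both cost models.
\end{theorem}

\begin{theorem}\label{t-lower}
Let $c<1.6$. If $n$ is large enough, then no randomized projective algorithm
for $n$ items is $c$-competitive in the full cost model.
\end{theorem}

The proof of Theorem~\ref{t-upper} uses Szemer\'edi's regularity lemma. The
resulting $\delta$ is extremely small, and we do not compute it.

Like \BIT\ in the description of \cite{AGS}, our algorithm orders the items by
\emph{critical requests}, and the critical request to an item is its last or
its second-to-last request with equal probability. The new ingredient is that
these choices are correlated between different items, depending on the
sequence so far. The effect on the cost is a quadratic form. We show that one
can make this form negative, online, whenever the sequence is nearly worst-case
for \COMB. The main tool is an energy increment argument of the kind that
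proves the regularity lemma \cite{Sz}.

Section~2 derives the quadratic form. Sections~3 and~4 show how to make it
negative on the next two requests to each item of a given set. Section~5
combines these local solutions and proves Theorem~\ref{t-upper}. Section~6,
which can be read independently, proves Theorem~\ref{t-lower}.

\section{Sign Algorithms}

In this section we define our class of algorithms and compute their cost. Up to
the end of Section~5 we use the partial cost model.

Let the initial list be $[a_1\ldots a_n]$. We imagine that $\sigma$ is preceded
by the requests $a_na_n\ldots a_1a_1$, which cost nothing. For the analysis we
append $a_1^3\ldots a_n^3$ to $\sigma$. This does not lower the online cost,
and it raises the optimum by $O(n^2)$. All costs below refer to the extended
sequence $\bar\sigma$.

We identify a request $e$ with its time. The previous and the next request to
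the same item are $e^-$ and $e^+$, with $e^+=\infty$ if there is none. The
\emph{depth} $d(e)$ is the number of distinct items requested strictly between
$e^-$ and $e$. Let $\Lambda=\sum_e d(e)$, which is the cost of \MTF.

\begin{definition}
A \emph{sign algorithm} chooses online a sign $s(e)=\pm1$ for each request $e$.
The critical request of the requested item then becomes $e$ if $s(e)=1$, and
$e^-$ if $s(e)=-1$. The list is sorted by critical requests, the latest first.
\end{definition}

Critical requests never move back in time, so free exchanges suffice. The
constant signs $1$ and $-1$ give \MTF\ and \TS. Independent uniform signs give
an algorithm \IND, which takes the place of \BIT. The name of an algorithm will
also denote its expected cost.

We use the phases of \cite{Al,ASW}. Consider only the requests to two given
items. A request is a \emph{repeat} if it is to the same item as the preceding
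one. A \emph{phase} of \emph{length} $m\ge0$ consists of the requests
$r_1,\ldots,r_{m+1}$ that follow a repeat $r_0$, up to and including the next
repeat $r_{m+1}$. Thus $r_0,\ldots,r_m$ alternate. The item of $r_0$
\emph{leads} the other item from $r_0$ until just before $r_{m+1}$. A phase is
\emph{slack} if $m$ is odd and $m\ge3$. Taking all phases of all pairs, let
\[
P=\sum\lceil m/2\rceil,\qquad
K=\sum_{m\ge1}\bigl(\lceil m/2\rceil-1\bigr),\qquad
J=\text{number of slack phases}.
\]
Note that $K$ counts the pairs $(r_{j-1},r_j)$ with $j$ odd and $3\le j\le m$.

\begin{definition}
Two requests $e<f$ of $\bar\sigma$ \emph{cross} if $e^-<f^-<e<f<e^+$. In this
case let $\ip ef=\ip fe$ be $1$ if $e^+<f^+$, and $-1$ otherwise. For all other
pairs let $\ip ef=0$. For real functions $u,v$ on the requests, let
$\ip uv=\sum_{e,f}\ip ef\,u(e)v(f)$. We identify a request with its indicator
function.
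\end{definition}

This form is symmetric, and $|\ip uv|\le\|u\|_1\|v\|_1$.

\begin{lemma}\label{l-cost}
We have $P\le\OPT(\sigma)+O(n^2)$, $\Lambda\le2P$, and
\begin{equation}\label{e-known}
\tfrac45\IND+\tfrac15\TS=1.6P-0.8J,\qquad
\tfrac12\MTF+\tfrac12\TS\le1.5P+\tfrac12K.
\end{equation}
A sign algorithm with $E[s(e)]=0$ for all $e$ has expected cost
$\IND+\frac18E\ip ss$.
\end{lemma}

\begin{proof}
The cost of any algorithm is a sum over pairs of items. Two consecutive
requests to different items of a pair, together with the paid exchanges between
them, contribute at least one. The couples $(r_0,r_1),(r_2,r_3),\ldots$ with
indices at most $m$ are disjoint, also across phases. This gives the bound
on~$P$.

Now consider a sign algorithm. After $r_0$ the leader is in front. So a phase
of length $0$ is free, and otherwise $r_1$ costs one. After $r_1$, its item is
in front if and only if $s(r_1)=1$. For $2\le j\le m$ the requests $e=r_{j-1}$
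and $f=r_j$ cross, and every crossing pair arises in this way. After $f$, the
item of $e$ is in front if and only if $s(e)=1$ and $s(f)=-1$. The phase
therefore has the following cost.
\[
\begin{array}{c|ccc}
&\MTF&\TS&\IND\\\hline
m=1&1&2&3/2\\
m\ge2&m&m-1&(3m+1)/4
\end{array}
\]
This gives (\ref{e-known}) and $\Lambda\le 2P$. If all signs have mean zero,
then $s(e)=1$, $s(f)=-1$ has probability $(1-E[s(e)s(f)])/4$. So the cost of
$r_{j+1}$ differs from its cost under \IND\ by $\frac14\ip ef E[s(e)s(f)]$. The
costs of $r_1$ and $r_2$ are as under \IND.
\end{proof}

By (\ref{e-known}), we already beat $1.6$ if $K\le P/10$, or if $J$ is a
constant fraction of $P$. Our task is to make $E\ip ss$ negative when $K$ is
large and $J$ is small.

\section{Windows and Tests}

In this section we state a local version of this task, and prepare its
solution.

A \emph{window} consists of a time $\tau$ between two requests of $\sigma$ and
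a set $V$ of $N\ge1$ items. For $x\in V$, let $x_0$ be the last request to $x$
before $\tau$, and let $x_1,x_2,x_3$ be the next three. The window
\emph{contains} the requests $x_1$ and $x_2$ for $x\in V$. A function on these
requests is \emph{online} if its value at $e$ is determined by random choices
made at $\tau$ and the sequence up to and including $e$.

Write $x\to y$ if $x_0<y_0$ and $x_1<y_1<x_2$. We say that the pair $(x,y)$ has
\begin{center}
\begin{tabular}{ll}
\emph{shape I} & if $x\to y$ and $y_2<x_2$,\\
\emph{shape II} & if $x\to y$ and $x_2<y_2<y_3<x_3$,\\
\emph{shape III} & if $x\to y$ and $x_3<y_2$.
\end{tabular}
\end{center}
The definition of the form gives
\begin{align}
\ip{x_1}{y_1}&=\one[x\to y]-2\cdot\one[(x,y)\text{ has shape I}]
\qquad\text{if }x_1<y_1,\label{e-11}\\
\ip{y_1}{x_2}&=\one[x_1<y_1<x_2<y_2]\cdot\bigl(2\cdot\one[y_2<x_3]-1\bigr).
\label{e-12}
\end{align}

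Let $H$ be the graph on $V$ that joins $x$ and $y$, where $x_0<y_0$, if $x$
leads $y$ at time $\tau$. It is known at time $\tau$. Let $T$ be the number of
edges $(x,y)$ with $x\to y$. Call $(x,y)$ \emph{broken} if it is an edge of
shape I or II, or a non-edge of shape III. Let $B$ be the number of broken
pairs.

A broken pair witnesses a slack phase. Indeed, write $y_0=r_j$ with $j\ge0$ in
the phase of $\{x,y\}$ that is running at time $\tau$. Then $j$ is odd if and
only if $x$ leads. For shapes I, II and III this phase has length $j+2$, $j+4$
and $j+3$, respectively.

\begin{theorem}\label{t-local}
For every $\rho>0$ there are $\delta_0,C_0>0$ with the following property. For
every window and every sequence up to $\tau$ there is an online function $v$
with values in $[-1,1]$ such that, for every continuation of the sequence,
\[
E\ip vv\le\delta_0(\rho N^2-T)+C_0B.
\]
\end{theorem}

The proof occupies this section and the next. We will reason as if the form
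were positive semidefinite and $B$ were zero, and deduce $T\le\rho N^2$. The
following notation turns such reasoning into an algorithm. From now on, $C$
denotes constants that depend only on parameters fixed in terms of $\rho$, and
not on $N$ or the sequence.

\begin{definition}
A \emph{test} is an online function $v$ with $|v|\le C/N$. For real functions
$Q,Q'$ of the continuation, write $Q\preceq Q'$ if there is a test $v$ such
that
\[
Q\le Q'-E\ip vv+CB/N^2\qquad\text{for every continuation.}
\]
\end{definition}

Such relations can be multiplied by a positive constant, by scaling the test.
They can be averaged with weights known at time $\tau$, by choosing one of the
tests at random. Hence boundedly many of them can be added or chained. Clearly
$Q\le Q'$ implies $Q\preceq Q'$. Moreover $B/N^2\preceq0$, and
$0\preceq\ip vv$ for every deterministic test $v$. If $p$ and $u$ are
deterministic tests with $\|u\|_1\le1$, and $\lambda>0$ is a constant, then the
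test $p-\lambda u$ shows that
\begin{equation}\label{e-resp}
\ip pu\preceq\frac{\ip pp}{2\lambda}+\frac\lambda2 .
\end{equation}
Theorem~\ref{t-local} follows, after scaling the test by $N/C$, once we show
\begin{equation}\label{e-goal}
T/N^2\preceq\rho .
\end{equation}

Two disjoint sets $U,U'\subseteq V$ form an \emph{$\eps$-regular} pair if, for
all subsets that contain at least an $\eps$ fraction of $U$ and of $U'$, the
edge density of $H$ between the subsets is within $\eps$ of that between $U$
and $U'$. The regularity lemma \cite{Sz} states that for all $\eps>0$ and $k_0$
there is a $k_1$ as follows. The vertices of any graph with at least $k_1$
vertices can be divided into an exceptional set, containing at most an $\eps$
fraction of them, and $k$ parts of equal size, $k_0\le k\le k_1$, so that all
but $\eps k^2$ pairs of parts are $\eps$-regular.

\begin{lemma}\label{l-shape}
For $0<\eps\le1/2$ there are $\eps'\in(0,\eps]$ and $C$ such that the following
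holds for every $\eps'$-regular pair $(U,U')$. If its density is at least
$\eps$, then at most $\eps|U||U'|+CB$ pairs in $U\times U'$ have shape I or II.
If its density is at most $1/2$, then the same bound holds for shape III.
\end{lemma}

\begin{proof}
Suppose that a set $S\subseteq U\times U'$ has at least $\beta|U||U'|$ pairs,
all of which satisfy a comparison $x_i<y_j$. Choose $x'\in U$ uniformly, and
consider the box $\{x: x_i\le x'_i\}\times\{y:y_j>x'_i\}$. The comparison holds
throughout the box. The box contains $(x,y)\in S$ whenever $(x',y)\in S$ and
$x_i\le x'_i$. If $y$ occurs in $d_y$ pairs of $S$, the expected number of
pairs of $S$ in the box is thus at least
$\sum_y d_y^2/(2|U|)\ge\beta^2|U||U'|/2$. Comparisons $y_j<x_i$ are treated
symmetrically.

Each shape is a conjunction of at most five comparisons. Suppose that more than
$\eps|U||U'|/2$ pairs have a given shape. We apply the above step to one
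comparison after the other, keeping only the pairs inside the box, and
intersect the boxes. This gives a box of at least $\gamma|U||U'|$ pairs, all of
that shape, where $\gamma=2(\eps/4)^{32}$. Let $\eps'=\min(\gamma,\eps/2)$. By
regularity and the assumption on the density, at least an $\eps/2$ fraction of
the box is broken. Then $|U||U'|\le2B/(\eps\gamma)$, and the claim follows.
\end{proof}

Call $X\subseteq V$ \emph{$\eps$-homogeneous of type 1} if, for every
continuation, at most $\eps|X|^2+CB$ pairs in $X\times X$ have shape III.
\emph{Type 2} is defined in the same way with the pairs of shape I or II. The
next lemma is the standard construction of a regular subset; compare \cite{CF}.

\begin{lemma}\label{l-hom}
For $0<\eps<1$ and a positive integer $b$ there are $\gamma>0$ and $N_1$ such
that every $W\subseteq V$ with $|W|\ge N_1$ contains an $\eps$-homogeneous set
$X$, determined by $H$, with $|X|\ge\gamma|W|$ and $|X|$ divisible by $b$.
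\end{lemma}

\begin{proof}
Let $k\ge2/\eps$ be a multiple of $b$, and let $\eps'$ be given by
Lemma~\ref{l-shape} for $\eps/2$. Apply the regularity lemma to $W$, with a
sufficiently small parameter and sufficiently many parts. By the theorems of
Tur\'an and Ramsey, there are $k$ parts that are pairwise $\eps'$-regular and
whose densities are all at least $1/2$ or all below $1/2$. Let $X$ be their
union. At most $\eps|X|^2/2$ pairs lie within a part, and Lemma~\ref{l-shape}
applies to the others.
\end{proof}

\section{The Energy of a Homogeneous Set}

In this section we divide a homogeneous set into cells, and show that its
requests interact only weakly within cells. We then deduce (\ref{e-goal}).

Fix an integer $h\ge2$, and put $\kappa=1/h$, $L=h^4$ and $\zeta=1/L=\kappa^4$.
Let $b_0=L$ and $b_{\ell+1}=L^{\ell+3}b_\ell$. Let $X\subseteq V$ have size
divisible by $b_L$. We define \emph{strips} and \emph{cells} of \emph{stages}
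$\ell=0,\ldots,L$.
\begin{itemize}
\item The only strip of stage $0$ is $X$. Each strip of stage $\ell$ is cut
into $L^{\ell+2}$ equal strips of stage $\ell+1$, consecutive in the order of
the requests $x_0$.
\item Each strip of stage $\ell$ is also cut into $L^{\ell+1}$ equal cells of
stage $\ell$, consecutive in the order of the requests $x_1$.
\end{itemize}
There are $b_\ell$ cells of stage $\ell$. The strips are known at time $\tau$,
and the cells of $x$ are known at time $x_1$. For $A\subseteq X$, let $\bar A$
be the function with value $1/|A|$ at the requests $x_1$ for $x\in A$, and $0$
elsewhere. The \emph{energy} $\En_\ell(X)\in[-1,1]$ is the average of
$\ip{\bar A}{\bar A}$ over the cells $A$ of stage $\ell$.

\begin{lemma}\label{l-energy}
Let $X$ be $(\zeta/b_L)$-homogeneous, with $|X|\ge N/C$. Then
\[
\frac1L\sum_{\ell=0}^{L-1}\En_\ell(X)\preceq O(\sqrt\kappa),
\]
where the constant in the $O$-term is absolute.
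\end{lemma}

We need some preparation. Fix $\ell<L$, and call the strips and cells of stage
$\ell+1$ \emph{fine}. Within each strip of stage $\ell$, sort the fine cells by
their earliest request $x_1$. Combine them, in this order, into \emph{groups}
of $r=L^{\ell+3}$ fine cells. A group has the size of a cell of stage $\ell$.
The \emph{address} of $x$ consists of its strip of stage $\ell$, the number of
its group, the number of its fine cell in the group, and its rank by $x_1$ in
that cell. The set of addresses is fixed in advance, and the address of $x$ is
known at time $x_1$.

A fine strip has $\zeta|G|$ elements, where $G$ is any group, and a strip of
stage $\ell$ has $\zeta r$ fine strips. A threshold on $y_0$ splits at most one
fine strip. A threshold on $y_1$ splits at most one fine cell in each fine
strip. Hence:
\begin{equation}\label{e-split}
\text{a threshold on $y_0$ or on $y_1$ splits at most $\zeta r$ of the $r$ fine
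cells of a group.}
\end{equation}

Choose a group $G$ uniformly, and then $x,y,z,w\in G$ independently and
uniformly. Until the proof of Lemma~\ref{l-energy} is complete, $E$ and $\prob$
refer to this choice, and the constants in $O$-terms are absolute.

Groups are close to cells of stage $\ell$. To see this, consider the first $k$
groups of a strip, and the time at which group $k+1$ receives its first request
$x_1$. The items of the strip whose request $x_1$ is earlier belong both to the
first $k$ groups and to the first $k$ cells of stage $\ell$. They make up all
but at most $\zeta|G|$ elements of these groups, since at most one fine cell
per fine strip is incomplete. So the $k$th group and the $k$th cell differ in
at most $4\zeta|G|$ elements, and
\begin{equation}\label{e-group}
E\ip{x_1}{y_1}=\En_\ell(X)\pm O(\zeta).
\end{equation}

Let $A_1,\ldots,A_r$ be the fine cells of $G$. Each $p_j=\bar A_j-\bar G$ is a
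test. The average of $\ip{p_j}{p_j}$ over $G$ and $j$ is
\begin{equation}\label{e-delta}
\Delta:=\En_{\ell+1}(X)-E\ip{x_1}{y_1}
=\En_{\ell+1}(X)-\En_\ell(X)\pm O(\zeta).
\end{equation}
Thus $0\preceq\Delta$. Put $\omega=\kappa+\Delta/\kappa^3$. We write
$O(\omega)$ for a positive absolute constant times $\omega$. Since
$0\preceq\Delta$, this constant may be increased on the right of $\preceq$.

A function $\varphi(x,y,z)\in[-1,1]$ is a \emph{prediction at $x_k$ about $y$},
where $k\in\{1,2\}$, if
\begin{itemize}
\item[(a)] given the addresses of $x,y,z$, its value is determined by the
sequence up to and including $x_k$, and
\item[(b)] it depends on $y$ only through at most four comparisons of $y_0$ or
$y_1$ with requests to $x$ or $z$.
\end{itemize}
We also use this term with the roles of $x,y,z$ permuted. If $\varphi$ is a
prediction, then so is $-\varphi$.

\begin{lemma}\label{l-pred}
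If $\varphi$ is a prediction at $x_k$ about $y$, then
\begin{equation}\label{e-swap}
E\bigl[\varphi\ip{y_1}{x_k}\bigr]\preceq
E\bigl[\varphi\ip{w_1}{x_k}\bigr]+O(\kappa\omega).
\end{equation}
If $k=2$, then moreover
\begin{equation}\label{e-zero}
E\bigl[\varphi\ip{y_1}{x_2}\bigr]\preceq O(\omega).
\end{equation}
\end{lemma}

\begin{proof}
Let $y'$ be chosen uniformly from the fine cell of $y$. By (b) and
(\ref{e-split}), we have $\varphi(x,y,z)=\varphi(x,y',z)$ except with
probability $4\zeta$. For $x\in G$, let $u_j(x_k)$ be $1/|G|$ times the average
of $\varphi(x,y',z)$ over $y'\in A_j$ and $z\in G$. Let $u_j$ be zero
elsewhere. By (a), $u_j$ is a test, and $\|u_j\|_1\le1$. Up to $O(\zeta)$, the
difference of the two expectations in (\ref{e-swap}) is the average of
$\ip{p_j}{u_j}$ over $G$ and $j$. Now (\ref{e-resp}) with $\lambda=\kappa^2$
gives (\ref{e-swap}).

For (\ref{e-zero}), let $\psi(x)$ be the average of $\varphi(x,y,z)$ over
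$y,z\in G$. Let $\pi(x)$ be the fraction of items $y\in G$ with $y_1<x_1$. Then
\[
\varphi'=\psi(x)\,\min\{1,\kappa/\pi(x)\}\,\one[y_1<x_1],
\]
taken to be $0$ if $\pi(x)=0$, is a prediction at $x_2$ about $y$. By
(\ref{e-12}), $\varphi'\ip{y_1}{x_2}$ is always zero. Applying (\ref{e-swap})
to $-\varphi'$ gives
\[
E\bigl[\psi(x)\min\{\pi(x),\kappa\}\ip{w_1}{x_2}\bigr]\preceq O(\kappa\omega).
\]
Since $\kappa|G|$ is an integer, $\prob(\pi(x)<\kappa)=\kappa$. So the left
side is at least $\kappa E[\varphi\ip{w_1}{x_2}]-\kappa^2$. Hence
$E[\varphi\ip{w_1}{x_2}]\preceq O(\omega)$, and (\ref{e-swap}) for $\varphi$
completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-energy}]
Call a pair \emph{rare} if it has shape III (for type 1), or shape I or II (for
type 2). There are $b_\ell$ groups, so homogeneity gives
$\prob((x,y)\text{ is rare})\preceq\zeta$. We first show that
\begin{equation}\label{e-step}
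E\ip{x_1}{y_1}\preceq O\bigl(\sqrt\kappa+\Delta\kappa^{-7/2}\bigr).
\end{equation}

\emph{Type 1.} The indicator of $x\to y$ is a prediction at $x_2$ about $y$. By
(\ref{e-12}),
\[
\one[x\to y]\ip{y_1}{x_2}
=\one[x\to y,\ x_2<y_2]-2\cdot\one[(x,y)\text{ has shape III}].
\]
By (\ref{e-11}) and (\ref{e-zero}),
$E\ip{x_1}{y_1}\le2\prob(x\to y,\ x_2<y_2)\preceq O(\omega)$. This implies
(\ref{e-step}).

\emph{Type 2.} Let $p=\prob(x\to y)$, so that $E\ip{x_1}{y_1}\le2p$. Put
\[
\chi=\one[x_1<y_1,\ y_0<x_0],\qquad
\theta=\one[x_0<y_0<z_0,\ x_1<y_1<z_1<x_2].
\]
By the Cauchy--Schwarz inequality and the symmetry between $x$ and $y$,
\begin{equation}\label{e-cs}
p^2\le\prob(x\to z,\ y\to z)
\le\zeta+2E\bigl[\chi\cdot\one[y\to z]\bigr]+2E[\theta].
\end{equation}
Here $\zeta$ bounds the probability that $x=y$.

The function $\chi$ is a prediction at $y_1$ about $x$, and
$\chi\ip{x_1}{y_1}=0$ by (\ref{e-11}). So (\ref{e-swap}), applied to $-\chi$,
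gives $E[\chi\ip{z_1}{y_1}]\preceq O(\kappa\omega)$. Unless $(y,z)$ or $(z,y)$
is rare, $\ip{z_1}{y_1}\ge\one[y\to z]$. Therefore
$E[\chi\cdot\one[y\to z]]\preceq O(\omega)$.

Next, suppose that $\theta=1$ and that none of $(x,y)$, $(y,z)$, $(x,z)$ is
rare. Then $x\to y$, and since shape I is excluded, $x_2<y_2$. Hence $y\to z$,
and likewise $y_2<z_2$. By (\ref{e-12}), the numbers
\[
\alpha=\ip{y_1}{x_2},\qquad\beta=\ip{z_1}{y_2},\qquad\gamma=\ip{z_1}{x_2}
\]
are $\pm1$. They equal $1$ if and only if $y_2<x_3$, $z_2<y_3$ and $z_2<x_3$,
respectively. If $\gamma=1$, then $y_2<z_2<x_3$, so $\alpha=1$. Since $(x,y)$
does not have shape II, we then get $x_3<y_3$, so $\beta=1$ as well. It follows
that, whatever the value of $\gamma$,
\[
1\le\alpha+2\cdot\one[\alpha=1]\,\beta-2\gamma .
\]
With $\theta'=\theta\cdot\one[x_2<y_2<x_3]$ we obtain
\[
E[\theta]\preceq E\bigl[\theta\ip{y_1}{x_2}\bigr]
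+2E\bigl[\theta'\ip{z_1}{y_2}\bigr]
+2E\bigl[-\theta\ip{z_1}{x_2}\bigr]+O(\zeta).
\]
Now $\theta$ is a prediction at $x_2$, both about $y$ and about $z$, and
$\theta'$ is a prediction at $y_2$ about $z$. Three applications of
(\ref{e-zero}) give $E[\theta]\preceq O(\omega)$. By (\ref{e-cs}),
$p^2\preceq O(\omega)$. Since $p\le\sqrt\kappa+p^2/\sqrt\kappa$, this proves
(\ref{e-step}).

By (\ref{e-group}), (\ref{e-delta}) and (\ref{e-step}), there are absolute
constants $c,c'>0$ with
\[
\En_\ell(X)\preceq c\sqrt\kappa
+c'\kappa^{-7/2}\bigl(\En_{\ell+1}(X)-\En_\ell(X)\bigr)
\qquad(0\le\ell<L).
\]
When we average over $\ell$, the last term telescopes to at most
$2c'\kappa^{-7/2}/L=2c'\sqrt\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-local}]
We prove (\ref{e-goal}), assuming $\rho\le1$. Let $\eta=\rho/10$. Choose $h$ so
large that $\zeta\le\eta$ and the bound in Lemma~\ref{l-energy} is at most
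$\eta^2$. Let $N_0$ be a sufficiently large constant.

First let $N\le N_0$. For an edge $(x,y)$ with $x_0<y_0$, take the test with
value $1/N$ at $x_1$ and $-\one[x\to y]/N$ at $y_1$. By (\ref{e-11}), it shows
that
\[
\one[x\to y]/N^2\preceq2\cdot\one[(x,y)\text{ has shape I}]/N^2.
\]
Adding these boundedly many relations gives $T/N^2\preceq2B/N^2\preceq0$.

Now let $N>N_0$. Take $\eps'$ from Lemma~\ref{l-shape} for $\eps=\eta$. The
regularity lemma with parameter $\eps'$ gives parts $V_1,\ldots,V_k$ of $V$,
where $1/\eta\le k\le C$. Call $(V_i,V_j)$ \emph{dense} if $i\ne j$ and the
pair is $\eps'$-regular of density at least $\eta$. All but $4\eta N^2$ edges
of $H$ lie in dense pairs. By Lemma~\ref{l-shape}, the dense pairs contain at
most $\eta N^2+CB$ pairs of shape~I.

Using Lemma~\ref{l-hom}, remove from each $V_i$ disjoint
$(\zeta/b_L)$-homogeneous sets $X$, of sizes divisible by $b_L$, until fewer
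than $\eta|V_i|$ items remain. Each $X$ has at least $N/C$ elements. All these
choices are made at time $\tau$.

Fix $\ell<L$. For a cell $A\subseteq X\subseteq V_i$ of stage $\ell$, let $Y_A$
be the set of items $y$ such that $y\in V_j$ for a dense pair $(V_i,V_j)$, and
$x_1<y_1$ for all $x\in A$. Let $u_A$ be the test with value $1/N$ at $y_1$ for
$y\in Y_A$. Consider the $T$ edges $(x,y)$ with $x\to y$. Such an edge belongs
to some $A\times Y_A$ unless
\begin{itemize}
\item it is not in a dense pair (at most $4\eta N^2$ edges), or
\item $x$ is in none of the sets $X$ (at most $\eta N^2$ edges), or
\item the time $y_1$ splits the cell of $x$ (at most $\zeta N^2$ edges, because
$y_1$ splits at most one cell per strip).
\end{itemize}
By (\ref{e-11}), and by (\ref{e-resp}) with $\lambda=\eta$,
\[
\frac T{N^2}\preceq8\eta+\sum_A\frac{|A|}N\ip{\bar A}{u_A}
\preceq9\eta+\frac1{2\eta}\sum_X\frac{|X|}N\En_\ell(X).
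\]
Averaging over $\ell$ and applying Lemma~\ref{l-energy} gives
$T/N^2\preceq10\eta=\rho$.
\end{proof}

\section{The Upper Bound}

In this section we open windows at all scales, and superpose the functions of
Theorem~\ref{t-local}. Put $R=10^8$ and $\rho=1/(1000R^2)$, and let
$\delta_0,C_0$ be as in that theorem.

For each \emph{level} $i\ge0$, divide $\sigma$ greedily into maximal
\emph{blocks} with at most $2^i$ distinct items, as in the analysis of paging
\cite{Fi}. At each boundary between two blocks we open a window $w$ of level
$i$. Its set $V_w$ consists of the items requested in the last $R$ blocks (or
in all previous blocks, if there are fewer), so $|V_w|\le R2^i$. A boundary is
recognized when the next request arrives, which is in time to choose the sign
of that request. No windows are opened in the appended part of $\bar\sigma$.

On each level, a request plays the role of $x_1$ in at most $R$ windows, and
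that of $x_2$ in at most $R$ windows. Let $n_i$ be the number of windows of
level $i$. Let $T_w$ and $B_w$ be the numbers $T$ and $B$ of the window $w$.

\begin{lemma}\label{l-windows}
The following hold, where $u$ is any positive integer.
\begin{itemize}
\item[(a)] $\sum_in_i4^i\le8\Lambda$.
\item[(b)] $\sum_wT_w\ge K-\Lambda/50-O(n^2)$.
\item[(c)] $\sum_wB_w\le3R^22^{-u}\Lambda+12uRJ$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A block of level $i$, together with the first request of the next block,
has $2^i+1$ distinct items. The first request to the $j$th of them has depth at
least $j-1$. Those with $j\ge2$ are used by only one block, and at least
$2^{i-1}$ of them have depth at least $2^{i-1}$. So
\[
\sum_in_i4^i\le\sum_e\ \sum_{i:\,2^{i}\le2d(e)}2^{i+1}\le8\Lambda .
\]

For (b) and (c) we use the following fact. Given a time $\tau$,
\begin{equation}\label{e-stab}
\text{at most $t+1$ requests $e$ satisfy $e^-<\tau<e$ and $d(e)\le t$.}
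\end{equation}
Indeed, these requests are to distinct items, and all the others count toward
the depth of the last one.

(b) Recall that $K$ counts certain crossing pairs $(e,f)=(r_{j-1},r_j)$. The
item of $e$ leads between $f^-$ and $e$, and each $e$ has at most $d(e)$
partners $f$. We discard the $O(n^2)$ pairs in which $e^-$ or $e$ is not in
$\sigma$. Assign to $e$ the largest level $i$ with
$2^i\le\max\{1,d(e)/100\}$. Then $d(e)<200\cdot2^i$.

Discard the pairs in which $f^-$ and $e$ are in the same block of level $i$.
For each $e$ there are at most $2^i-1\le d(e)/100$ of them. Also discard all
pairs of $e$ if more than $R$ boundaries of level $i$ lie between $e^-$ and
$e$. By (\ref{e-stab}), this concerns at most $200\cdot2^in_i/R$ requests of
level $i$. By (a), it concerns at most $200^2\cdot8\Lambda/R\le\Lambda/100$
pairs in total.

For each remaining pair, a window of level $i$ opens between $f^-$ and $e$. Its
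set includes the items $x$ of $e$ and $y$ of $f$. In this window $x_1=e$,
$y_1=f$ and $x\to y$, and $x$ leads $y$. So the pair is counted in $T_w$.

(c) Let $(x,y)$ be broken in a window of level $i$. Then $d(x_1)\ge1$, because
$x_0<y_0<x_1$. By (\ref{e-stab}), at most $2^{i-u+1}$ items $x$ of the window
have $1\le d(x_1)\le2^{i-u}$. By (a), such items account for at most
$16R2^{-u}\Lambda$ broken pairs over all windows. The broken pairs with
$d(x_1)\ge2^{i+u}$ number at most
\[
\sum_e\ \sum_{i:\,2^{i+u}\le d(e)}R\cdot R2^i\le2R^22^{-u}\Lambda .
\]
Every other broken pair witnesses a slack phase, and $x_1$ is one of the last
three requests to $x$ in that phase. Given the phase, there are at most six
choices for $x_1$. Given $x_1$, there are at most $2u$ choices for the level,
and at most $R$ windows on each level.
\end{proof}

\begin{definition}[\textbf{Algorithm \COR}]
Let $q$ be a large constant. Choose a residue modulo $q$ uniformly, and call a
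window \emph{active} if its level has this residue. When a window $w$ opens,
draw the function $v_w$ of Theorem~\ref{t-local} and an independent uniform
sign $\xi_w$. At a request $e$, consider the active windows that contain $e$,
and keep only those of the highest level among them. Choose $s(e)=\pm1$, using
fresh randomness, with mean
\[
\frac1{2R}\sum_{w\text{ kept}}\xi_wv_w(e)\in[-1,1].
\]
\end{definition}

\begin{lemma}\label{l-cor}
There are absolute constants $q$ and $\delta_1,C_1>0$ such that
\[
\COR\le\IND+\delta_1(P/10-K)+C_1J+O(n^2).
\]
\end{lemma}

\begin{proof}
The signs $s(e)$ have mean zero, by the symmetry of the $\xi_w$. For an active
window $w$, let $\tilde v_w$ agree with $v_w$ at the requests where $w$ is
kept, and be zero elsewhere. Since the $\xi_w$ are independent and
$\ip ee=0$,
\[
E\ip ss=\frac1{4R^2}\,E\sum_{w\text{ active}}\ip{\tilde v_w}{\tilde v_w}.
\]
If $w$ has level $i$, then each request at which it is not kept changes
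$\ip{v_w}{v_w}$ by at most $4R2^i$. We charge this to a window kept at that
request. A window of level $i'$ contains at most $2R2^{i'}$ requests. For each
of them it is charged at most
\[
\sum_{i\le i'-q}2R\cdot4R2^i\le16R^22^{i'-q}.
\]
By Lemma~\ref{l-windows}(a), the total charge is at most $256R^32^{-q}\Lambda$.
Each window is active with probability $1/q$. Lemma~\ref{l-cost} and
Theorem~\ref{t-local} therefore give
\[
32R^2q\,(\COR-\IND)\le
\sum_w\bigl(\delta_0(\rho|V_w|^2-T_w)+C_0B_w\bigr)+256R^3q2^{-q}\Lambda .
\]
By Lemma~\ref{l-windows}(a), (b) and $\Lambda\le2P$, we have
\[
\sum_w(\rho|V_w|^2-T_w)\le0.016P+0.04P-K+O(n^2).
\]
Choose $u$ and $q$ so that $3C_0R^22^{-u}$ and $256R^3q2^{-q}$ are at most
$\delta_0/100$. By Lemma~\ref{l-windows}(c), the remaining terms are then at
most $0.04\delta_0P+12uRC_0J$. The claim follows with
$\delta_1=\delta_0/(32R^2q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-upper}]
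Let $\alpha>0$ and $\beta=2\alpha\delta_1$, where $\alpha$ is so small that
$\alpha\max\{1,C_1\}\le0.8(1-\beta)$. At the start, choose one of four
algorithms with the following probabilities.
\[
\begin{array}{cccc}
\COR&\IND&\TS&\MTF\\\hline
\alpha&\frac45(1-\beta)-\alpha&\frac15(1-\beta)+\frac12\beta&\frac12\beta
\end{array}
\]
By (\ref{e-known}) and Lemma~\ref{l-cor}, the expected cost is at most
\[
(1-\beta)(1.6P-0.8J)+\beta\bigl(1.5P+\tfrac12K\bigr)
+\alpha\delta_1(P/10-K)+\alpha C_1J+O(n^2).
\]
The terms in $K$ cancel, and the coefficient of $J$ is not positive. What
remains is $(1.6-\delta)P+O(n^2)$ with $\delta=\alpha\delta_1/10$. By
Lemma~\ref{l-cost}, this proves the theorem for partial costs. Passing to full
costs adds $|\sigma|$ to both the online and the optimal cost. This preserves
the inequality, since $1.6-\delta\ge1$.
\end{proof}

\section{The Lower Bound in the Full Cost Model}

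In this section we prove Theorem~\ref{t-lower}. The two-item sequence and the
random offsets come from \cite{AGS}. We realize that sequence on all pairs at
once, by scanning the list in the manner of Teia \cite{Te}. Degenerate behavior
is excluded by a second, random sequence.

We need the following part of the characterization of projective algorithms.
The symbol $x^i$ stands for item $x$ after $i$ requests to it.

\begin{theorem}[{\cite[Section 5]{AGS}}]\label{t-char}
For a deterministic projective algorithm, the symbols $x^i$ can be partitioned
into \emph{containers}, each of which is small, positive or negative. A small
container involves at most two items. Each $x^i$ in a positive or negative
container has a number $f(x^i)\in\{0,\ldots,i-1\}$, and its critical request is
request number $i-f(x^i)$ to $x$. After any sequence with $i$ requests to $x$
and $j$ requests to $y\ne x$, the following holds. If $x^i$ and $y^j$ are in
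different containers, then these containers determine the order of $x$ and $y$.
If they share a positive (negative) container, then the item with the later
(earlier) critical request is in front.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t-lower}]
Let $M\ge6$ and $n\ge M^4$, and suppose that a randomized projective algorithm
is $c$-competitive with $c<1.6$. We show that $c\ge1.6-O(1/M)$, which proves
the theorem. Let $k$ be large enough that the additive constant is at most $k$,
and $k\ge M$. Put $Z=kM^3$.

Call $(x^i,y^j)$ \emph{exceptional} if the two symbols share a small container.
Call it \emph{regular} if they share a positive container and
$f(x^i),f(y^j)<M$. Call it \emph{irregular} otherwise. Draw a deterministic
algorithm from the given distribution, a uniform pair of distinct items $x,y$,
and independent uniform $i,j\in\{1,\ldots,Z\}$. Let $p_{\rm exc}$,
$p_{\rm reg}$ and $p_{\rm irr}$ be the probabilities of the three cases. A
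symbol shares a small container with symbols of at most one other item, so
$p_{\rm exc}\le1/(n-1)$.

Both our sequences start with \emph{round $0$}. It takes the items in uniformly
random order and requests each item $x$ exactly $t_x$ times in a row, where the
$t_x$ are independent and uniform in $\{1,\ldots,Z\}$. Then follow $k$
\emph{periods}, independent of the $t_x$, each with at most $5M$ requests to
each item. We measure costs in units of $k\binom n2$. Round $0$ costs the
offline algorithm at most $nZ+n^2$, which is $O(1/M)$ units.

Serving a request costs at least the number of items in front of the requested
item before it is served. Fix a pair $x,y$, all random orders, and a request to
$x$ or $y$ in the periods. For non-exceptional $(x^i,y^j)$, let $I(i,j)$
indicate that the rule of Theorem~\ref{t-char} for $(x^i,y^j)$ puts the
requested item behind the other one. Here we locate the critical requests by
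counting backward from the given request, and regard the runs of round $0$ as
arbitrarily long. For exceptional pairs let $I(i,j)=0$.

The pair contributes at least $I(t_x+a,t_y+b)$ to the cost of this request,
where $a,b\le5kM$ count the earlier requests to $x$ and $y$ in the periods.
Replacing this by $I(t_x,t_y)$ changes the expectation by at most
$10kM/Z=10/M^2$, and hence by $O(1/M)$ per period. We may therefore compute the
cost of the pair with one \emph{fixed} uniform $(i,j)$, at a total loss of
$O(1/M)$ units. Write $f_x=f(x^i)$ and $f_y=f(y^j)$.

\emph{The first sequence.} Each period is a round that takes the items in a
fresh uniformly random order and requests each of them $M$ times in a row. The
cost of \MTF\ is $O(1)$ units. We claim that an irregular pair has expected
cost at least $M/4$ per round. For different containers this is clear. In the
other two cases we consider a request to $y$, and count how many rounds ago the
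critical requests occurred, stopping at round $0$.

For a positive container, assume $f_y\ge f_x$, so that $f_y\ge M$. The critical
request to $y$ lies at least $\lfloor f_y/M\rfloor\ge1$ rounds back. With
probability $1/2$, item $x$ precedes $y$ in the current round, and then its
critical request lies $\lfloor f_x/M\rfloor$ rounds back.

For a negative container, assume $f_y\le f_x$. The critical request to $y$ lies
at most $1+\lfloor f_y/M\rfloor$ rounds back. With probability $1/2$, item $x$
follows $y$ in the current round, and then its critical request lies
$1+\lfloor f_x/M\rfloor$ rounds back.

In both cases, given this event, either $x$ is in front, or the two critical
requests are in the same earlier round. In the latter case $x$ is in front with
probability $1/2$. This proves the claim. Competitiveness now gives
$p_{\rm irr}M/4=O(1)$, and so $p_{\rm reg}\ge1-O(1/M)$.

\emph{The second sequence.} Let $U=a_1\ldots a_n$ and $D=a_n\ldots a_1$. Let
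$U^*$ and $D^*$ arise from them by repeating each request $M$ times. Each
period is
\[
U\,U^*\;D\,D^*\;U\,U\,U^*\;D\,D\,D^* .
\]
The offline algorithm starts with the list $[a_1\ldots a_n]$. It moves
requested items to the front during $U^*$ and $D^*$, and otherwise leaves the
list alone. Each of the ten scans then has partial cost $\binom n2$. The full
cost is therefore $10+O(1/M)$ units.

Up to a cyclic shift, every pair sees the period
\[
x^{M+1}\,y\,x^M\;y^{M+1}\,x\,y^M\;x^{M+1}\,yxy\,x^M\;y^{M+1}\,xyx\,y^M .
\]
This is the sequence of \cite[Section 4]{AGS} with four runs lengthened. As
there, a regular pair pays at least $16$ in each period after the first. We
repeat the count. The four direct changes from one long run to another cost
$4+2(f_x+f_y)$ together. The two interruptions $y$ and $yxy$ of runs of $x$
cause a total cost of
\[
5+2f_x+\one[f_x=0]\ \text{ if }f_y=0,\qquad
3+f_x\ \text{ if }f_y=1,\qquad
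\text{at least }3\ \text{ if }f_y\ge2 .
\]
The interruptions of runs of $y$ are symmetric. For $(f_x,f_y)$ equal to
$(0,0)$, $(1,0)$, $(1,1)$ and $(2,0)$, the sums are $16$, $16$, $16$ and $20$.
For $f_x+f_y\ge3$ the sum is at least $10+3+3$.

The expected online cost is thus at least $16p_{\rm reg}-O(1/M)=16-O(1/M)$
units. Hence $c\ge1.6-O(1/M)$.
\end{proof}

\section{Conclusions}

On lists of arbitrary length, the best ratio of a projective algorithm is
exactly $1.6$ in both cost models, and the best ratio of an unrestricted
algorithm is strictly smaller. Its exact value remains open.

Our algorithm is not projective, but its cost is compared only with the sum $P$
over pairs of items. So the usual pairwise lower bound on $\OPT$ is strong
enough to get below $1.6$.

The constant $\delta$ obtained here is of no practical size. It would be
interesting to find a simple rule for correlating the signs that gives a
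visible improvement, and to determine the best ratio that sign algorithms can
reach.

\end{document}
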